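\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Pp}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ric}{\operatorname{Ric}}

\title{Fundamental groups of open log Calabi--Yau varieties}
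\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the complement of a simple normal crossing divisor $D$ in a projective manifold $X$ has virtually two-step nilpotent fundamental group if $-(K_X+D)$ is nef. We also prove that a smooth affine variety of logarithmic Kodaira dimension zero has virtually abelian fundamental group. The same method reduces the nilpotency conjecture for special quasi-projective varieties to two conjectures on projective varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
By Yau's theorem and the splitting theorem of Cheeger and Gromoll, a compact K\"ahler manifold with $c_1=0$ has virtually abelian fundamental group. The same holds for projective manifolds with nef anticanonical class \cite{DPS,Pau,Zha}. Campana's abelianity conjecture \cite{Cam04} predicts it for all special compact K\"ahler manifolds.

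Open varieties behave differently. Cadorel, Deng and Yamanoi \cite{CDY} observed that a Heisenberg group can occur, and proposed the \emph{nilpotency conjecture}: a special smooth quasi-projective variety has virtually nilpotent fundamental group. The basic case is a log Calabi--Yau manifold $U=X\setminus D$, where $X$ is a projective manifold, $D$ has simple normal crossings and $K_X+D\equiv0$. In this paper we settle this case in every dimension, and also the case of affine varieties of logarithmic Kodaira dimension zero.

Let us recall the closest earlier results. In \cite{CDY}, the conjecture is proved for the image of the fundamental group under any complex linear representation. For the group itself, Gachet, Liu and Moraga \cite{GLM} treat log Calabi--Yau surface pairs. Braun \cite{Bra} proves finiteness for klt log Fano pairs, and Braun and Figueroa \cite{BF} study klt Calabi--Yau pairs of small coregularity. Nori's theorem \cite{Nor} applies when the components of $D$ are sufficiently positive. Our results need no linearity or residual finiteness of the group, no bound on the dimension, and no positivity of the components of $D$.

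The following picture explains the approach. One may regard $U$ as a limit of the orbifolds $(X,(1-1/r)D)$ as $r\to\infty$. These carry K\"ahler metrics of almost nonnegative Ricci curvature, which control $\pi_1(X)$. However, the $r$-th orbifold forgets the $r$-th power of each loop around $D$, and a nontrivial element of $\pi_1(U)$ could a priori be forgotten for every $r$. We recover the missing information from rational curves. Suppose that a punctured rational curve $C\to U$ can be moved through a general point of $U$ \emph{without moving its punctures}. We then have a map $C\times M\to U$ whose second factor dominates $U$. Hence the image of $\pi_1(C)$ commutes with a subgroup of finite index. Our main task is to find such a curve through each component of $D$.

The rational curves come from a theorem in a recent preprint of Z.~Xu \cite{Xu}: the smooth locus of a klt Fano variety contains a free rational curve. Its proof uses logarithmic bend-and-break, established by Chen and Tseng \cite{CT}. Freeness alone allows the punctures to move, so a further argument is needed to fix them.

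We do not prove the nilpotency conjecture for all special varieties. In that generality, we derive it from the existence of good minimal models and from the abelianity conjecture for smooth loci of projective Calabi--Yau varieties with canonical singularities. These two hypotheses are used only in Section \ref{sec:special}.

\subsection{A summary of the paper}
We work over $\C$. Let $X$ be a normal projective variety and $\Delta$ a boundary with standard coefficients. The paper has four main steps.
\begin{enumerate}
\item We recall the group $\pi_1(X,\Delta)$, and show that log free rational curves give elements with finite conjugacy classes (Section \ref{sec:general}).
\item We apply this to loops around $\lfloor\Delta\rfloor$, using a Mori fiber space and a cone over its general fiber (Section \ref{sec:loops}). The lemma which fixes the punctures is proved in the Appendix.
\item For log smooth pairs, we control the quotient by these loops using orbifolds with large isotropy along $\lfloor\Delta\rfloor$ (Section \ref{sec:limit}).
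\item We treat affine varieties and special varieties (Section \ref{sec:appl}).
\end{enumerate}

The outcome of the first two steps is the following statement.

\begin{thm}[see Theorem \ref{thm:loops}]
Suppose that $(X,\Delta)$ is log canonical and $-(K_X+\Delta)$ is nef. Then a small loop around any component of $\lfloor\Delta\rfloor$ has finitely many conjugates in $\pi_1(X,\Delta)$.
\end{thm}

Thus, up to finite index, removing $\lfloor\Delta\rfloor$ changes the fundamental group only by a central extension. This leads to our two main results.

\begin{thm}[see Theorem \ref{thm:snc}]
Let $X$ be a projective manifold and $D$ a reduced simple normal crossing divisor with $-(K_X+D)$ nef. Then $\pi_1(X\setminus D)$ has a subgroup of finite index which is nilpotent of class at most two. If $\pi_1(X)$ is finite, then $\pi_1(X\setminus D)$ is virtually abelian.
\end{thm}

\begin{thm}[= Theorem \ref{thm:affine}]
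Let $U$ be a smooth affine variety with $\bar\kappa(U)=0$. Then $\pi_1(U)$ has a subgroup of finite index isomorphic to $\Z^k$, with $k\le\dim U$.
\end{thm}

The conditional statement on special varieties is Theorem \ref{thm:special}.

\section{Fundamental groups of pairs}\label{sec:general}
This section fixes the notation and relates rational curves to conjugacy classes. For singularities of pairs we follow \cite{KM,Kol13}.

\subsection{General theory}
Let $X$ be a normal variety. A boundary is \emph{standard} if it has the form
\[
\Delta=\sum_i\Big(1-\frac1{m_i}\Big)\Delta_i,\qquad m_i\in\{2,3,\dots,\infty\},
\]
with distinct prime divisors $\Delta_i$. We always write $\Delta_0=\Delta-\lfloor\Delta\rfloor$. A \emph{meridian} of a prime divisor is the boundary of a small disc transversal to it at a general point. It is well defined up to conjugacy.

\begin{defn}
The group $\pi_1(X,\Delta)$ is the quotient of $\pi_1(X_\reg\setminus\Supp\Delta)$ by the normal subgroup generated by the elements $\gamma_i^{m_i}$ with $m_i<\infty$, where $\gamma_i$ is a meridian of $\Delta_i$.
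\end{defn}

This group is finitely generated. It does not change if we remove a closed subset of codimension at least two, and the group of a dense open subset surjects onto it. Hence a birational contraction $Y\dashrightarrow X'$, with $\Delta'$ the pushforward of $\Delta_Y$, induces a surjection
\begin{equation}\label{eqn:contraction}
\pi_1(X',\Delta')\longrightarrow\pi_1(Y,\Delta_Y)
\end{equation}
which preserves the meridians of divisors on $X'$. There is also a surjection
\begin{equation}\label{eqn:fill}
\pi_1(X,\Delta)\longrightarrow\pi_1(X,\Delta_0).
\end{equation}
Its kernel is normally generated by the meridians of the components of $\lfloor\Delta\rfloor$.

\begin{lem}\label{lem:group}
Let $K$ be the normal subgroup of a group $G$ generated by finitely many elements with finite conjugacy classes. Then the centralizer $G'$ of $K$ has finite index in $G$. The group $K\cap G'$ is finitely generated, central in $G'$, and of finite index in $K$.
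\end{lem}
\begin{proof}
The union of the conjugacy classes is a finite set generating $K$. The group $G'$ is the kernel of the action of $G$ on this set.
\end{proof}

\begin{thm}[Braun {\cite[Theorem 2]{Bra}}]\label{thm:braun}
Let $X$ be projective, $\Delta_0$ standard, and $B\ge0$ a $\Q$-divisor. If $(X,\Delta_0+B)$ is klt and $-(K_X+\Delta_0+B)$ is ample, then $\pi_1(X,\Delta_0)$ is finite.
\end{thm}

\subsection{Log free curves}
Let $P$ be a smooth quasi-projective variety and $E\subset P$ a smooth divisor, possibly disconnected. A nonconstant map $f:\Pp^1\to P$ is \emph{free} if $f^*T_P$ is globally generated.

\begin{defn}
A nonconstant map $f:\Pp^1\to P$ is \emph{log free} if it is transversal to $E$ and $f^*T_P(-\log E)$ is globally generated.
\end{defn}

If $f$ is transversal to $E$ and $f^*E=p_1+\dots+p_\ell$, we have an exact sequence
\begin{equation}\label{eqn:logseq}
0\longrightarrow f^*T_P(-\log E)\longrightarrow f^*T_P\longrightarrow\bigoplus_{j=1}^\ell N_{E/P,f(p_j)}\longrightarrow0.
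\end{equation}
In particular, a log free curve is free. The next lemma is a version of Gottlieb's observation \cite{Got} on evaluation maps. Curves with fixed punctures and trivial logarithmic tangent bundle also play a central role in \cite{KY}.

\begin{lem}\label{lem:central}
Let $f$ be log free. A meridian of any component of $E$ met by $f$ has finitely many conjugates in $\pi_1(P\setminus E)$.
\end{lem}
\begin{proof}
Put $C=\Pp^1\setminus\{p_1,\dots,p_\ell\}$ and fix $c\in C$. The scheme $\Hom(\Pp^1,P)$ is smooth at $f$. Since $H^1(f^*T_P(-\log E))=0$, the sequence \eqref{eqn:logseq} shows that the conditions $g(p_j)\in E$ are transversal at $f$. So they define a subscheme which is smooth at $f$, with tangent space $H^0(f^*T_P(-\log E))$.

Let $M$ be a smooth connected Zariski neighborhood of $f$ in this subscheme, on which $g(c)\notin E$. For $g\in M$, the effective divisor $g^*E$ has degree $\ell$ and contains every $p_j$. Thus $g^*E=\sum p_j$, and evaluation gives a morphism
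\[
C\times M\longrightarrow P\setminus E.
\]
By global generation, its restriction to $\{c\}\times M$ is smooth at $f$, hence dominant. So the image of $\pi_1(M)$ has finite index in $\pi_1(P\setminus E)$ by \cite[Proposition 2.10]{Kol95}. It commutes with the image of $\pi_1(C)$, which contains the required meridians.
\end{proof}

\section{Loops around the boundary}\label{sec:loops}
We now prove the statement on conjugacy classes. The relative form below will be needed in Section \ref{sec:special}.

\begin{thm}\label{thm:loops}
Let $X\to S$ be a surjective morphism of normal projective varieties. Let $\Delta$ be a standard boundary and $B\ge0$ a $\Q$-divisor. Suppose that $(X,\Delta+B)$ is log canonical and that $-(K_X+\Delta+B)$ is nef over $S$. If a component $D_1$ of $\lfloor\Delta\rfloor$ dominates $S$, then its meridian has finitely many conjugates in $\pi_1(X,\Delta)$.
\end{thm}

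The proof has three parts. We first make $D_1$ ample on the fibers of a Mori fiber space, a device also used in \cite{KX}. We then pass to a cone over the general fiber. This removes the fractional coefficients and makes the singularities outside the boundary canonical. Finally, we find a log free curve on the cone and apply Lemma \ref{lem:central}.

\subsection{Reduction to a Mori fiber space}

\begin{prop}\label{prop:mfs}
In the setting of Theorem \ref{thm:loops}, there are a $\Q$-factorial projective variety $X'$ birational to $X$, a standard boundary $\Delta'$ on $X'$, and a fibration $X'\to Z$ of relative Picard number one with $\dim Z<\dim X'$, such that the following hold.
\begin{enumerate}
\item $(X',\Delta')$ is log canonical and $(X',\Delta'_0)$ is klt.
\item $-(K_{X'}+\Delta')$ is nef over $Z$.
\item The transform $D_1'$ of $D_1$ is a component of $\lfloor\Delta'\rfloor$ and is ample over $Z$.
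\item There is a surjection $\pi_1(X',\Delta')\to\pi_1(X,\Delta)$ sending a meridian of $D_1'$ to a meridian of $D_1$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $Y\to X$ be a $\Q$-factorial dlt modification of $(X,\Delta+B)$; see \cite[Theorem 1.34]{Kol13}. Its boundary is $\Gamma=\Delta_Y+B_Y$. Here $B_Y$ is the strict transform of $B$, and $\Delta_Y$ is the strict transform of $\Delta$ plus the reduced exceptional divisor. The varieties $Y\setminus\lfloor\Delta_Y\rfloor$ and $X\setminus\lfloor\Delta\rfloor$ agree in codimension one, so $\pi_1(Y,\Delta_Y)=\pi_1(X,\Delta)$. We keep the name $D_1$ for its strict transform, and put
\[
M=-(K_Y+\Gamma),\qquad \Gamma_1=\Gamma-D_1.
\]

Since $D_1$ dominates $S$, there is an ample $\Q$-divisor $A$ such that $A-D_1$ is not pseudoeffective over $S$. For small rational $\delta>0$, the divisor $M+A+\delta\lfloor\Gamma_1\rfloor$ is ample over $S$. Choose a general effective $\Q$-divisor $A_1$ which is $\Q$-linearly equivalent to it over $S$, and set
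\[
\Theta=\Gamma_1-\delta\lfloor\Gamma_1\rfloor+A_1.
\]
Then $(Y,\Theta)$ is klt, $\Theta\ge(\Delta_Y)_0$, and $K_Y+\Theta\sim_{\Q,S}A-D_1$. By \cite[Corollary 1.3.3]{BCHM}, a $(K_Y+\Theta)$-minimal model program over $S$ ends with a Mori fiber space $X'\to Z$. We denote pushforwards to $X'$ by a prime, and write $\Delta',B'$ for those of $\Delta_Y,B_Y$.

The divisors $A'$, $B'$ and $M'$ are pseudoeffective over $S$. So they are nonnegative on a covering family of curves contracted to $Z$. As the relative Picard number is one, they are nef over $Z$. Since $D_1'-A'$ is ample over $Z$, so is $D_1'$. In particular $D_1'\ne0$, which gives (3). The equality $-(K_{X'}+\Delta')=B'+M'$ gives (2), and \eqref{eqn:contraction} gives (4).

The pair $(X',\Theta')$ is klt, hence so is $(X',\Delta_0')$. Finally, let $p:W\to Y$ and $q:W\to X'$ be a common resolution. The divisor $p^*M$ is $q$-nef, so $p^*M\le q^*M'$ by the negativity lemma. In other words,
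\[
q^*(K_{X'}+\Gamma')\le p^*(K_Y+\Gamma).
\]
Therefore $(X',\Gamma')$ is log canonical, and so is $(X',\Delta')$.
\end{proof}

\subsection{The anticanonical cone}\label{sec:cone}
Let $F$ be a general fiber of $X'\to Z$. Denote the restrictions of $\Delta'$, $\Delta_0'$ and $\lfloor\Delta'\rfloor$ by $\Delta_F$, $\Delta_{F,0}$ and $D_F$. Then $(F,\Delta_F)$ is log canonical, $(F,\Delta_{F,0})$ is klt, and
\[
L=-(K_F+\Delta_{F,0})=-(K_F+\Delta_F)+D_F
\]
is ample. On a klt log Fano pair, numerical and $\Q$-linear equivalence of $\Q$-Cartier divisors agree. Since the relative Picard number is one, we obtain
\begin{equation}\label{eqn:prop}
D_F\sim_\Q cL,\qquad D_1'|_F\sim_\Q c_1L,\qquad 0<c_1\le c\le1.
\end{equation}

Define
\[
R=\bigoplus_{k\ge0}H^0(F,\lfloor kL\rfloor),\qquad V=\Proj R[s],\qquad\deg s=1.
\]
Let $V_\infty=\{s=0\}$, and let $o$ be the vertex of $V\setminus V_\infty=\Spec R$. Write $D_V$ for the cone over $D_F$, and put $E_V=D_V+V_\infty$. We have
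\begin{equation}\label{eqn:total}
V\setminus\{o\}=\Spec_F\bigoplus_{k\ge0}\sO_F(\lfloor -kL\rfloor).
\end{equation}

We describe \eqref{eqn:total} over the open set where $F$ and $\Supp\Delta_F$ are smooth. Take the root stack of order $m_i$ along each component of $\Delta_{F,0}$. Then \eqref{eqn:total} is the coarse space of the total space of its anticanonical bundle, and $V_\infty$ is the zero section. Each isotropy group acts faithfully on the fiber of this bundle. So the stacky points of the total space lie on the zero section, and have codimension two.

\begin{lem}\label{lem:cone}
The variety $V$ is klt Fano, the pair $(V,E_V)$ is log canonical, and $V\setminus E_V$ has canonical singularities. The divisor $E_V$ and the cone over $D_1'|_F$ are ample $\Q$-Cartier divisors. Moreover,
\[
-(K_V+E_V)\sim_\Q\lambda E_V,\qquad\lambda=\frac{1-c}{1+c}\ge0.
\]
\end{lem}
\begin{proof}
Choose $N$ such that $NL$ is Cartier, and let $\mu_N$ act on $s$. The quotient $\bar V=V/\mu_N$ is the usual projective cone over $(F,NL)$. Write $H$ for its divisor at infinity and $C(\cdot)$ for the cone over a divisor on $F$.

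By the description above, $\tau:V\to\bar V$ has ramification index $N$ along $V_\infty$ and $m_i$ over the components of $C(\Delta_{F,0})$. It is unramified along all other divisors. Hence
\begin{align*}
K_V&=\tau^*\big(K_{\bar V}+C(\Delta_{F,0})+(1-\tfrac1N)H\big),\\
K_V+E_V&=\tau^*\big(K_{\bar V}+C(\Delta_F)+H\big).
\end{align*}
The first pair on the right is klt and the second is log canonical. Away from the vertex, this holds because $\bar V$ is a line bundle over $F$ with zero section $H$. At the vertex, it follows from \cite[Lemma 3.1]{Kol13} and the relations
\[
K_F+\Delta_{F,0}=-L,\qquad K_F+\Delta_F\sim_\Q-(1-c)L.
\]
By \cite[Proposition 5.20]{KM}, $V$ is klt and $(V,E_V)$ is log canonical.

Away from the vertex, $K_{\bar V}+H$ and $H$ are linearly equivalent to the pullbacks of $K_F$ and $NL$. Also $\tau^*H=NV_\infty$. So \eqref{eqn:prop} gives
\[
-K_V\sim_\Q2V_\infty,\qquad E_V\sim_\Q(1+c)V_\infty,
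\]
and the cone over $D_1'|_F$ is $\Q$-linearly equivalent to $c_1V_\infty$. As $V_\infty$ is ample, the statements on divisor classes follow.

Outside codimension two, $V\setminus V_\infty$ is the $\C^*$-bundle of the anticanonical bundle of the root stack. Its canonical bundle is pulled back from the stack, and is therefore trivial. A klt variety with Cartier canonical divisor is canonical. This proves the remaining assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:loops}}
Let $X^\circ\subset X'$ be the open set where $X'$ and $\Supp\Delta'$ are smooth, and let $\cX$ be the root stack of $(X^\circ,\Delta_0')$. In the total space of $-K_\cX$, consider the union of the zero section and the preimage of $\lfloor\Delta'\rfloor$. Remove the singular locus of this divisor and all stacky points. We obtain a smooth quasi-projective variety $P$ with a smooth divisor $E$.

The variety $P\setminus E$ is a $\C^*$-bundle over the stack $\cX\setminus\lfloor\Delta'\rfloor$. So there is a surjection
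\begin{equation}\label{eqn:bundle}
\pi_1(P\setminus E)\longrightarrow\pi_1(X',\Delta').
\end{equation}
It sends a meridian of the preimage $E_1$ of $D_1'$ to a meridian of $D_1'$.

By Section \ref{sec:cone}, a general fiber of $P\to Z$ is an open set $V^\circ\subset V$ whose complement has codimension at least two, and $E|_{V^\circ}=E_V|_{V^\circ}$. By Lemma \ref{lem:cone} and Lemma \ref{lem:key} in the Appendix, there is a log free curve $f:\Pp^1\to V^\circ$. It meets $E_1$, because the cone over $D_1'|_F$ is ample.

Both $P$ and $E$ are smooth over $Z$ along a general fiber. Thus we have an exact sequence
\[
0\longrightarrow f^*T_{V^\circ}(-\log E_V)\longrightarrow f^*T_P(-\log E)\longrightarrow\sO_{\Pp^1}^{\oplus\dim Z}\longrightarrow0,
\]
and $f$ is log free in $P$. By Lemma \ref{lem:central}, a meridian of $E_1$ has finitely many conjugates. This property passes to quotients, so the theorem follows from \eqref{eqn:bundle} and Proposition \ref{prop:mfs}(4). \qed

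\begin{cor}\label{cor:central}
Let $X$ be projective, $\Delta$ standard, and $B\ge0$ a $\Q$-divisor. Suppose that $(X,\Delta+B)$ is log canonical and $-(K_X+\Delta+B)$ is nef.
\begin{enumerate}
\item A subgroup of finite index in $\pi_1(X,\Delta)$ is a central extension of a subgroup of finite index in $\pi_1(X,\Delta_0)$ by a finitely generated abelian group.
\item If $(X,\Delta_0+B_1)$ is a klt log Fano pair for some $B_1\ge0$, then $\pi_1(X,\Delta)$ is virtually abelian.
\end{enumerate}
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:loops} with $S$ a point, and then Lemma \ref{lem:group} to the kernel of \eqref{eqn:fill}. This gives (1). Part (2) follows from (1) and Theorem \ref{thm:braun}.
\end{proof}

\begin{ex}
For $(\Pp^1,\infty+\frac12[0]+\frac12[1])$, the group is infinite dihedral. The meridian at $\infty$ is conjugate to its inverse, so we must pass to a subgroup of finite index. For three concurrent lines $D\subset\Pp^2$, we have $K_{\Pp^2}+D\sim0$, but the group is free of rank two. So log canonicity cannot be dropped.
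\end{ex}

\section{Log smooth pairs as limits of orbifolds}\label{sec:limit}
In this section, $X$ is a projective manifold of dimension $n$, and $\Delta$ is a standard boundary with simple normal crossing support such that $-(K_X+\Delta)$ is nef. We write $D=\lfloor\Delta\rfloor$.

\begin{thm}\label{thm:snc}
The group $\pi_1(X,\Delta)$ has a subgroup of finite index which is nilpotent of class at most two. If $\pi_1(X,\Delta_0)$ is finite, then $\pi_1(X,\Delta)$ is virtually abelian.
\end{thm}

By Corollary \ref{cor:central}(1), it remains to prove the following.

\begin{prop}\label{prop:compact}
The group $G_0=\pi_1(X,\Delta_0)$ is virtually abelian.
\end{prop}

We claim no novelty for the method of this proposition. It is due to Demailly--Peternell--Schneider and P\u aun \cite{DPS,Pau}, and was used for orbifolds in \cite{CC}. See also \cite{FGSW} for the group $\pi_1(X)$. Since $-(K_X+\Delta_0)$ need not be nef, we have to vary the orbifold, and we include the details.

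\subsection{Orbifold metrics and short loops}
Fix a K\"ahler form $\omega_0$ on $X$ such that $[\omega_0]+2\pi[D]$ is a K\"ahler class. For an integer $r\ge2$, let $\cX_r$ be the orbifold associated with $\Delta_0+(1-1/r)D$. The class
\[
2\pi c_1(\cX_r)+\frac1r[\omega_0]=-2\pi[K_X+\Delta]+\frac1r\big([\omega_0]+2\pi[D]\big)
\]
is K\"ahler on $X$, so it contains an orbifold K\"ahler form $\eta_r$. By the Aubin--Yau theorem for orbifolds, there is an orbifold K\"ahler form $\omega_r\in[\omega_0]$ with
\begin{equation}\label{eqn:ricci}
\Ric(\omega_r)=-\frac1r\omega_r+\eta_r\ge-\frac1r\omega_r.
\end{equation}

\begin{lem}\label{lem:short}
There is a constant $R_0$, independent of $r$, such that $G_0$ is generated by loops of $\omega_r$-length at most $R_0$ based at some point $y_r\in X\setminus\Supp\Delta$.
\end{lem}
\begin{proof}
Choose finitely many smooth loops in $X\setminus\Supp\Delta$, based at a point $y_0$, which generate $G_0$. Trivialize the tangent bundle along each loop and use the exponential map of $\omega_0$. This gives a closed ball $\mathbb B$ around $y_0$ and smooth maps
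\[
\varphi_j:\mathbb B\times[0,1]\longrightarrow X\setminus\Supp\Delta,\qquad\varphi_j(y,0)=\varphi_j(y,1)=y,
\]
such that each $\varphi_j(\cdot,t)$ is an embedding. For every $y\in\mathbb B$, the loops $\varphi_j(y,\cdot)$ generate $G_0$.

We have $\omega_r\le(\operatorname{tr}_{\omega_0}\omega_r)\,\omega_0$ on $X\setminus\Supp\Delta$. Changing variables by $\varphi_j(\cdot,t)$, we get
\[
\int_{\mathbb B}\sum_j\int_0^1|\partial_t\varphi_j|_{\omega_r}^2\,dt\;\omega_0^n
\le C\int_X\omega_r\wedge\omega_0^{n-1}=C\int_X\omega_0^n,
\]
with $C$ independent of $r$. Choose $y_r$ where the integrand over $\mathbb B$ is at most its mean. The Cauchy--Schwarz inequality then bounds the lengths.
\end{proof}

\subsection{Passing to the limit}
We use the generalized Margulis lemma of Breuillard, Green and Tao.

\begin{thm}[{\cite[Corollary 1.15]{BGT}}]\label{thm:bgt}
For every $k$ there is $\varepsilon(k)>0$ with the following property. Suppose that every ball of radius $4$ in a metric space is covered by $k$ balls of radius $1$. Let a group act on it by isometries, so that only finitely many elements move a given point by less than a given distance. Then, for any point, the elements moving it by at most $\varepsilon(k)$ generate a virtually nilpotent group.
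\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:compact}]
The group $G_0$ is a quotient of the orbifold fundamental group of $\cX_r$. Equip the corresponding orbifold cover with the pullback of $\omega_r/r$. It is complete, and $G_0$ acts on it properly discontinuously by isometries. By \eqref{eqn:ricci}, its Ricci curvature is at least $-1$. The Bishop--Gromov inequality for orbifolds \cite{Bor} gives a covering constant $k$ depending only on $n$.

By Lemma \ref{lem:short}, $G_0$ is generated by elements which move a lift of $y_r$ by at most $R_0/\sqrt r$. For large $r$, Theorem \ref{thm:bgt} shows that $G_0$ is virtually nilpotent.

Let $\Lambda\subset G_0$ be a torsion-free nilpotent subgroup of finite index, and let $X_1\to X$ be the corresponding finite normal cover. Its ramification indices divide the multiplicities of $\Delta_0$. So $K_X+\Delta$ pulls back to $K_{X_1}+\Delta_1$, where $\Delta_1\ge0$ and $(X_1,\Delta_1)$ is log canonical. The local groups of the orbifold $(X,\Delta_0)$ are finite, so $\Lambda$ acts freely on the space underlying its universal cover. Thus $\Lambda$ is a quotient of $\pi_1(X_1)$, and hence of $\pi_1(X_2)$ for a resolution $X_2\to X_1$.

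By Zhang's theorem \cite{Zha}, a smooth model of a projective log canonical pair with nef anti-log-canonical divisor has surjective Albanese map. Therefore the cup product $\bigwedge^2H^1(X_2,\Q)\to H^2(X_2,\Q)$ is injective. Its kernel is dual to the second lower central quotient of $\pi_1(X_2)$ tensored with $\Q$ (compare \cite{Cam95}). It follows that $[\Lambda,\Lambda]/[\Lambda,[\Lambda,\Lambda]]$ is finite. As $\Lambda$ is nilpotent, $[\Lambda,\Lambda]$ is finite, and so it is trivial.
\end{proof}

\begin{ex}\label{ex:heis}
Class two does occur, as observed in \cite{CDY}. Let $L$ be a line bundle of nonzero degree on an elliptic curve. Take $X=\Pp(\sO\oplus L)$, and let $D$ be the sum of the two distinguished sections. Then $K_X+D\sim0$, and $\pi_1(X\setminus D)$ is a Heisenberg group.
\end{ex}

\section{Affine varieties and special varieties}\label{sec:appl}
Minimal models are usually singular. In this section we use the fact that Theorem \ref{thm:loops} allows arbitrary log canonical singularities.

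\subsection{Affine varieties of logarithmic Kodaira dimension zero}

\begin{thm}\label{thm:affine}
Let $U$ be a smooth affine variety with $\bar\kappa(U)=0$. Then $\pi_1(U)$ has a subgroup of finite index isomorphic to $\Z^k$, with $k\le\dim U$.
\end{thm}
\begin{proof}
Resolve a projective closure of $U$ by blow-ups at infinity. This gives a simple normal crossing compactification $(X,D)$ and an effective ample divisor $A$ with support $D$. For small rational $\delta>0$ and general effective $A_1\sim_\Q A$, put $\Theta=D-\delta A+\delta A_1$. Then $(X,\Theta)$ is klt, $\Theta$ is big, and $\Theta\sim_\Q D$.

By \cite[Theorem 1.2 and Corollary 3.9.2]{BCHM}, $(X,\Theta)$ has a good minimal model $(X',\Theta')$. Let $D'$ be the pushforward of $D$. The map $X\dashrightarrow X'$ is $(K_X+D)$-negative, so $(X',D')$ is log canonical. Since $\bar\kappa(U)=0$, we have
\[
K_{X'}+D'\sim_\Q K_{X'}+\Theta'\sim_\Q0.
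\]
Write $\Theta'\sim_\Q A_2+N$, with $A_2$ ample and $N$ effective. For small $\varepsilon>0$, the pair $(X',(1-\varepsilon)\Theta'+\varepsilon N)$ is klt log Fano. So $\pi_1(X',D')$ is virtually abelian by Corollary \ref{cor:central}(2). By \eqref{eqn:contraction}, so is $\pi_1(U)$.

A finite \'etale cover of $U$ is again affine with $\bar\kappa=0$. To bound the rank, we may thus assume that $\pi_1(U)=\Z^k$. As $X$ is birational to a klt log Fano pair, $H^1(X,\sO_X)=0$. Hence the quasi-Albanese variety of $U$ is a torus of dimension $k$. By Kawamata's theorem \cite[Theorem 28]{Kaw}, the quasi-Albanese map is dominant when $\bar\kappa=0$. Therefore $k\le\dim U$.
\end{proof}

\subsection{A reduction of the nilpotency conjecture}\label{sec:special}
Let $U$ be a smooth quasi-projective variety with a simple normal crossing compactification $(X,D)$. Following \cite{Cam11}, $U$ is \emph{special} if every invertible subsheaf $\cL\subset\Omega_X^p(\log D)$ with $p\ge1$ satisfies $\kappa(\cL)<p$. Consider the following two conjectural statements.
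\begin{itemize}
\item[$(\mathrm G_n)$] Let $(Z,\Delta)$ be a projective log smooth pair of dimension at most $n$, with $\Delta$ standard and $K_Z+\Delta$ pseudoeffective. Then there is a birational contraction to a $\Q$-factorial dlt minimal model $(Z',\Delta')$ with $K_{Z'}+\Delta'$ semiample.
\item[$(\mathrm A_n)$] If $F$ is projective of dimension at most $n$, with canonical singularities and $K_F\sim0$, then $\pi_1(F_\reg)$ is virtually abelian.
\end{itemize}

\begin{thm}\label{thm:special}
Assume $(\mathrm G_n)$ and $(\mathrm A_n)$. Then every special smooth quasi-projective variety $U$ of dimension $n$ has virtually nilpotent fundamental group.
\end{thm}
\begin{proof}
We follow Campana's strategy of decomposing a special variety into a tower of fibrations. It suffices to show that $\pi_1(U)$ is virtually polycyclic. Indeed, such a group is linear by the Auslander--Swan theorem, and every complex linear image of $\pi_1(U)$ is virtually nilpotent by \cite{CDY}. Recall that virtually polycyclic groups are closed under quotients and extensions.

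Say that a quotient $H$ of $\pi_1(U)$ is \emph{defined in dimension $p$} if there are a dense open set $U^\circ\subset U$, a smooth variety $W$ of dimension $p$ and a dominant morphism $\varphi:U^\circ\to W$, such that $\pi_1(U^\circ)\to H$ factors through $\pi_1(W)$. We prove by induction on $p\le n$ that every such $H$ is virtually polycyclic. For $p=0$ the group is trivial. The case $W=U$ gives the theorem.

Let $p>0$. After shrinking $W$, choose a simple normal crossing compactification $Z$ such that every prime divisor of $X$ dominates either $Z$ or a divisor of $Z$. This is possible for two reasons. On a given model, only finitely many divisors of $X$ fail the condition. Moreover, a divisorial valuation restricts to a trivial or divisorial valuation of $\C(W)$.

For a prime divisor $Q\subset Z$, let $m_Q$ be the order of its meridian in $H$, and put $\Delta=\sum(1-1/m_Q)Q$. Then $H$ is a quotient of $\pi_1(Z,\Delta)$.

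\smallskip
\emph{Step 1. The divisor $K_Z+\Delta$ is not big.}
Let $\cL\subset\Omega_X^p(\log D)$ be the saturation of $\varphi^*K_Z$, and let $\sigma$ be a section of $N(K_Z+\Delta)$ with $N$ sufficiently divisible. We check that the rational section $\varphi^*\sigma$ of $\cL^{\otimes N}$ is regular along each prime divisor $T\subset X$.

This is clear if $T$ dominates $Z$. Otherwise, $T$ dominates a divisor $Q=\{z_1=0\}$, and $\varphi^*z_1$ vanishes along $T$ to some order $e$. Near a general point of $Q$, the section $\sigma$ is a regular multiple of
\[
z_1^{N/m_Q}\Big(\frac{dz_1}{z_1}\wedge dz_2\wedge\dots\wedge dz_p\Big)^{\otimes N}.
\]
The form in parentheses pulls back to a form with at most a logarithmic pole along $T$. This settles the case $T\subset D$. If $T\not\subset D$, its meridian is trivial in $\pi_1(U)$, so $m_Q$ is finite and divides $e$. Then $\varphi^*z_1^{N/m_Q}$ vanishes to order at least $N$ and cancels the pole. We conclude that $\kappa(K_Z+\Delta)\le\kappa(\cL)<p$.

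\smallskip
\emph{Step 2. Reduction to a fiber.}
Let $Z\dashrightarrow Z'$ be a birational contraction and $Z'\to S$ a morphism with connected fibers and $\dim S<p$. Let $(F,\Delta_F)$ be a general fiber of $(Z',\Delta')$. We claim that $H$ is virtually polycyclic if $\pi_1(F,\Delta_F)$ is.

Shrink $W$ so that it is open in $Z'$ and is a topological fiber bundle over a smooth open set $S^\circ\subset S$. The image $H_F$ of $\pi_1(F\cap W)$ in $H$ is normal, and $H/H_F$ is defined in dimension $\dim S$. The map $\pi_1(F\cap W)\to H$ factors as
\[
\pi_1(F\cap W)\twoheadrightarrow\pi_1(F,\Delta_F)\longrightarrow\pi_1(Z',\Delta')\longrightarrow\pi_1(Z,\Delta)\longrightarrow H.
\]
So $H_F$ is a quotient of $\pi_1(F,\Delta_F)$, and the claim follows by induction.

\smallskip
\emph{Step 3. Suppose that $K_Z+\Delta$ is not pseudoeffective.}
By \cite{BCHM}, a minimal model program with scaling of an ample divisor ends with a $\Q$-factorial dlt Mori fiber space. On its general fiber, $-(K_F+\Delta_F)$ is ample. For small $\varepsilon>0$, the pair $(F,\Delta_F-\varepsilon\lfloor\Delta_F\rfloor)$ is klt log Fano. By Corollary \ref{cor:central}(2), $\pi_1(F,\Delta_F)$ is virtually abelian, and Step 2 applies.

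Note that Steps 2 and 3 work for any standard boundary $\Delta$, supported on $Z\setminus W$, such that $\pi_1(W)\to H$ factors through $\pi_1(Z,\Delta)$.

\smallskip
\emph{Step 4. Suppose that $K_Z+\Delta$ is pseudoeffective.}
Take $(Z',\Delta')$ as in $(\mathrm G_n)$, and let $Z'\to S$ be the fibration defined by $K_{Z'}+\Delta'$. By Step 1, $\dim S<p$. The general fiber is dlt, with $K_F+\Delta_F\sim_\Q0$.

Assume first that $\lfloor\Delta_F\rfloor=0$, so that $(F,\Delta_F)$ is klt. Its index one cover $F_1\to F$ has ramification index $m_i$ along each component of $\Delta_F$ and is otherwise unramified in codimension one. The variety $F_1$ is klt with $K_{F_1}\sim0$, hence canonical. The group $\pi_1((F_1)_\reg)$ maps onto a subgroup of finite index in $\pi_1(F,\Delta_F)$. We conclude by $(\mathrm A_n)$ and Step 2.

Otherwise, let $D^h\subset Z$ be the strict transform of the sum of those components of $\lfloor\Delta'\rfloor$ which dominate $S$. Let $K\subset H$ be the normal subgroup generated by their meridians. By Theorem \ref{thm:loops} and Lemma \ref{lem:group}, $K$ is finitely generated and virtually abelian.

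The group $H/K$ is a quotient of $\pi_1(Z,\Delta-D^h)$. The pushforward of $K_Z+\Delta-D^h$ to $Z'$ restricts to the class of $-\lfloor\Delta_F\rfloor$ on $F$, so this divisor is not pseudoeffective. By Step 3, $H/K$ is virtually polycyclic, and hence so is $H$.
\end{proof}

\appendix
\section{A lemma on free rational curves}
This appendix constructs the log free curves used in Section \ref{sec:loops}. The input is the following theorem.

\begin{thm}[Z.~Xu {\cite[Theorem 1.1]{Xu}}]\label{thm:xu}
The smooth locus of a klt Fano variety contains a free rational curve.
\end{thm}

Throughout the appendix, $V$ is a klt Fano variety and $E$ is a reduced ample $\Q$-Cartier divisor such that
\begin{itemize}
\item $(V,E)$ is log canonical;
\item $V\setminus E$ has canonical singularities;
\item $-(K_V+E)\sim_\Q\lambda E$ for some $\lambda\ge0$.
\end{itemize}

\begin{lem}\label{lem:key}
Let $V^\circ\subset V_\reg$ be an open set on which $E$ is smooth, and whose complement in $V$ has codimension at least two. Then $(V^\circ,E|_{V^\circ})$ contains a log free curve.
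\end{lem}

We will show that the points where a free curve meets $E$ can be prescribed generically. To do so, we let them all collide. The limits are affine lines in $V\setminus E$, and we begin by bounding the dimension of their space.

Fix $q>0$ such that $qE$ is very ample. Embed $V\subset\Pp^N$ so that the coordinate $X_0$ has divisor $qE$. Then $V\setminus E$ is closed in $\A^N$. For $x\in V\setminus E$, let $\mathcal P_d(x)$ be the variety of polynomial maps $g:\A^1\to V\setminus E$ of degree at most $d$ with $g(0)=x$.

\begin{lem}\label{lem:poly}
For very general $x$ and every $d$, we have $\dim\mathcal P_d(x)\le\lambda d/q$.
\end{lem}
\begin{proof}
Let $\pi:V'\to V$ be a log resolution of $(V,E)$, and put $E'=\pi^{-1}(E)_{\mathrm{red}}=\sum E_j'$. We have
\begin{equation}\label{eqn:disc}
K_{V'}+E'=\pi^*(K_V+E)+\Xi,
\end{equation}
where $\Xi$ is exceptional and effective. For divisors in $E'$, this follows from log canonicity. For the other divisors, it follows because $V\setminus E$ is canonical. We take $x$ in the open set over which $\pi$ is an isomorphism. A nonconstant $g\in\mathcal P_d(x)$ then lifts uniquely to a map $g':\Pp^1\to V'$ with $(g')^{-1}(E')=\{\infty\}$.

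For a tuple $k=(k_j)$ of nonnegative integers, let $\mathcal H_k$ be the scheme of maps $g':\Pp^1\to V'$ with $(g')^*E_j'=k_j[\infty]$ for all $j$. A first order deformation preserves these divisors exactly when it multiplies the pullbacks of their local equations by units. So the tangent space of $\mathcal H_k$ at $g'$ is $H^0(\mathcal T)$, where
\[
\mathcal T=(g')^*T_{V'}(-\log E').
\]

Stratify all the $\mathcal H_k$ into countably many smooth varieties, and apply generic smoothness to evaluation at $0$ on each stratum. For very general $x$, it follows that $H^0(\mathcal T)\to\mathcal T|_0$ is surjective whenever $g'(0)=x$. Thus $\mathcal T$ is a sum of line bundles of nonnegative degrees.

The space of maps in $\mathcal H_k$ sending $0$ to $x$ therefore has tangent space of dimension
\[
h^0(\mathcal T(-1))=\deg\mathcal T=-(K_{V'}+E')\cdot g'.
\]
By \eqref{eqn:disc}, this is at most $\lambda\,\pi^*E\cdot g'$. If $g'$ lifts an element of $\mathcal P_d(x)$, then $\pi^*E\cdot g'\le d/q$. Hence $\mathcal P_d(x)$ is covered by the constant map and countably many constructible sets of dimension at most $\lambda d/q$.
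\end{proof}

The next proof uses based quasimaps and their map to a symmetric power of $\A^1$, as in the zastava spaces of \cite{FM}.

\begin{proof}[Proof of Lemma \ref{lem:key}]
By Theorem \ref{thm:xu}, there is a free curve in $V_\reg$. The evaluation map on the space of free curves is smooth \cite[II.3.5]{Kol96}. So a general deformation lies in $V^\circ$, and by generic smoothness it is transversal to $E$. We may also arrange that it sends $\infty$ to a point $x\notin E$ for which Lemma \ref{lem:poly} holds.

Let $M$ be an irreducible component of the space of free maps $f:\Pp^1\to V^\circ$ which are transversal to $E$ and satisfy $f(\infty)=x$. Put $\ell=E\cdot f$ and $d=q\ell$. Then $M$ is smooth, and
\begin{equation}\label{eqn:dimM}
\dim M=-K_V\cdot f=(1+\lambda)\ell.
\end{equation}
We claim that the morphism
\[
\rho:M\longrightarrow\operatorname{Sym}^\ell\A^1,\qquad f\longmapsto f^*E
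\]
is dominant.

Choose the coordinates $X_1,\dots,X_N$ to vanish at $x$. Each $f\in M$ has a unique expression $(f_0:\dots:f_N)$ by polynomials in $t$, where $f_0$ is monic of degree $d$ and $\deg f_i<d$ for $i>0$. The divisor of $f_0$ is $q\,\rho(f)$. Let $\overline M$ be the closure of $M$ in the affine space of all such tuples, and let
\[
\bar\rho:\overline M\longrightarrow\A^d,\qquad(f_0,\dots,f_N)\longmapsto f_0.
\]
The images of $\rho$ and $\bar\rho$ have the same dimension.

Rescaling $t$ preserves $M$. As $a\to\infty$, the tuple $(a^{-d}f_i(at))_i$ tends to $(t^d,0,\dots,0)$. So the fiber $\bar\rho^{-1}(t^d)$ is nonempty. Every tuple in $\overline M$ satisfies the homogeneous equations of $V$. For a tuple in this fiber, put $u=1/t$ and
\[
g(u)=\big(f_1(t)/t^d,\dots,f_N(t)/t^d\big).
\]
Then $g\in\mathcal P_d(x)$, and $g$ determines the tuple. By Lemma \ref{lem:poly}, the fiber has dimension at most $\lambda\ell$.

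Since $\overline M$ is irreducible, the fiber dimension theorem and \eqref{eqn:dimM} show that the image of $\bar\rho$ has dimension at least $\ell$. This proves the claim.

At a general $f\in M$, the differential
\[
d\rho:H^0\big(f^*T_{V^\circ}(-\infty)\big)\longrightarrow H^0\big(f^*\sO_E(E)\big)
\]
is therefore surjective. We also have $H^1(f^*T_{V^\circ}(-\infty))=0$, because $f$ is free. Twisting \eqref{eqn:logseq} by $\sO_{\Pp^1}(-\infty)$, we obtain
\[
H^1\big(f^*T_{V^\circ}(-\log E)\otimes\sO_{\Pp^1}(-1)\big)=0.
\]
Thus $f$ is log free.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[Bor]{Bor} J.~Borzellino, \emph{Orbifolds of maximal diameter}, Indiana Univ. Math. J. \textbf{42} (1993).

\bibitem[Bra]{Bra} L.~Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. \textbf{226} (2021).

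\bibitem[BF]{BF} L.~Braun and F.~Figueroa, \emph{Fundamental groups, coregularity, and low dimensional klt Calabi--Yau pairs}, preprint (2024).

\bibitem[BGT]{BGT} E.~Breuillard, B.~Green and T.~Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES \textbf{116} (2012).

\bibitem[CDY]{CDY} B.~Cadorel, Y.~Deng and K.~Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225.

\bibitem[Cam95]{Cam95} F.~Campana, \emph{Remarques sur les groupes de K\"ahler nilpotents}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{28} (1995).

\bibitem[Cam04]{Cam04} F.~Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier \textbf{54} (2004).

\bibitem[Cam11]{Cam11} F.~Campana, \emph{Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes}, J. Inst. Math. Jussieu \textbf{10} (2011).

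\bibitem[CC]{CC} F.~Campana and B.~Claudon, \emph{Abelianity conjecture for special compact K\"ahler 3-folds}, Proc. Edinb. Math. Soc. \textbf{57} (2014).

\bibitem[CT]{CT} J.-C.~Chen and H.-H.~Tseng, \emph{On rational curves relative to a divisor}, arXiv:2611.05809.

\bibitem[DPS]{DPS} J.-P.~Demailly, T.~Peternell and M.~Schneider, \emph{K\"ahler manifolds with numerically effective Ricci class}, Compositio Math. \textbf{89} (1993).

\bibitem[FM]{FM} M.~Finkelberg and I.~Mirkovi\'c, \emph{Semi-infinite flags. I. Case of global curve $\Pp^1$}, Amer. Math. Soc. Transl. Ser. 2 \textbf{194} (1999).

\bibitem[FGSW]{FGSW} X.~Fu, B.~Guo, J.~Song and J.~Wang, \emph{Fundamental groups of compact K\"ahler varieties with nef anti-canonical bundle}, preprint.

\bibitem[GLM]{GLM} C.~Gachet, Z.~Liu and J.~Moraga, \emph{Fundamental groups of log Calabi--Yau surfaces}, arXiv:2312.03981.

\bibitem[Got]{Got} D.~Gottlieb, \emph{A certain subgroup of the fundamental group}, Amer. J. Math. \textbf{87} (1965).

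\bibitem[Kaw]{Kaw} Y.~Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. \textbf{43} (1981).

\bibitem[KY]{KY} S.~Keel and T.~Y.~Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. \textbf{198} (2023).

\bibitem[Kol95]{Kol95} J.~Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[KX]{KX} J.~Koll\'ar and C.~Xu, \emph{The dual complex of Calabi--Yau pairs}, Invent. Math. \textbf{205} (2016).

\bibitem[Nor]{Nor} M.~Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{16} (1983).

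\bibitem[Pau]{Pau} M.~P\u aun, \emph{Sur le groupe fondamental des vari\'et\'es k\"ahl\'eriennes compactes \`a classe de Ricci num\'eriquement effective}, C. R. Acad. Sci. Paris \textbf{324} (1997).

\bibitem[Xu]{Xu} Z.~Xu, \emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\bibitem[Zha]{Zha} Q.~Zhang, \emph{On projective varieties with nef anticanonical divisors}, Math. Ann. \textbf{332} (2005).

\end{thebibliography}
\end{document}
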